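\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\renewcommand{\P}{\mathbb P}
\newcommand{\Sp}{\mathbb S}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\bd}{\partial}
\newcommand{\Ka}{K^{\mathrm{alg}}}

\begin{document}

\title{The nonexistence of topologically invariant intersection $K$-theory and intersection bordism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\begin{abstract}
Goresky and MacPherson asked whether generalized homology theories have analogues of intersection homology. We show that the answer is negative if these are to be topological invariants that compute the homology of small resolutions. We construct homeomorphic complex projective varieties whose small resolutions have nonisomorphic complex $K$-groups, real $K$-groups, and complex, oriented, and spin bordism groups. On pseudomanifolds we decide the question for every ring spectrum: a natural intersection theory with these properties exists if and only if the spectrum is a product of Eilenberg--MacLane spectra. We also show that duality cannot be substituted for the condition on small resolutions. For each Morava $K$-theory of finite positive height at an odd prime, there is a space whose integral Deligne sheaf is self-dual but on which that theory has no self-dual constructible extension.
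\end{abstract}

\section{Introduction}

In this paper we study how far the coefficients of intersection homology can be generalized. Middle perversity intersection homology is a homeomorphism invariant, it agrees with the homology of any small resolution, and over a field it satisfies Poincar\'e duality on spaces with strata of even codimension \cite{GM2}. We show that for $K$-theory the first of these properties is incompatible with each of the other two. The conflict with small resolutions already occurs among projective varieties and at the level of abstract groups.

\paragraph{Background.}
Over $\Z$, topological invariance and the small resolution property persist, while duality is obstructed by torsion in the links, as Goresky and Siegel found \cite{GS}. Friedman \cite{Fr} showed that this obstruction can be absorbed into the Deligne sheaf by truncating in a way that keeps track of torsion. He obtained an integral duality theorem on all pseudomanifolds and raised the matter of topological invariance for the resulting theories.

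The next coefficients to consider are spectra. In their 1984 problem list \cite{GMP}, Goresky and MacPherson asked for intersection versions of generalized theories such as $K$-theory and cobordism. The problem was taken up by Rourke and Sanderson \cite{RS}, and there are positive results of two kinds. Banagl \cite{Ba} constructed topologically invariant theories for rational spectra. Without rationalizing, there are constructions that use algebraic geometry. P\u adurariu \cite{Pa} defines a graded intersection version of algebraic $K$-theory as a subquotient of the $K$-theory of a resolution. Hone and Williamson \cite{HW} find a summand common to the direct images of all resolutions, with coefficients in suitably finite ring spectra; see also McNamara \cite{Mc} for ordinary coefficients.

In the negative direction, it is well known that two small resolutions of one variety can have different cohomology rings. This causes trouble for theories that are not complex orientable, an observation that for $KO$ we believe is due to McClure. The results of \cite{HW} indicate that one should not expect such trouble for complex $K$-theory. To our knowledge it has remained open whether the $K$-theory or complex bordism of a small resolution is determined by the topology of the singular space.

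\paragraph{Results.}
For a prime $p$ and a finite complex $Y$, put
\[k_p(Y)=\dim_{\F_p}K^0(Y;\Z/p)+\dim_{\F_p}K^1(Y;\Z/p),\]
where $K$ is complex topological $K$-theory and, in this definition, $p$ is odd.

\begin{theorem}\label{T: main}
For every odd prime $p$ there are normal complex projective varieties $X,X'$ and small resolutions $Y\to X$, $Y'\to X'$, with $Y,Y'$ smooth and projective, such that $X$ and $X'$ are orientation-preservingly homeomorphic and $k_p(Y)\neq k_p(Y')$.
\end{theorem}

Necessarily $Y$ and $Y'$ have the same integral homology, namely the intersection homology of $X$.

\begin{corollary}\label{C: main}
Let $E$ be one of $KU$, $KO$, $ku$, $ko$, $MU$, $MSO$, $MSpin$. It is impossible to assign graded abelian groups $IE_*(X)$ to complex projective varieties so that homeomorphic varieties receive isomorphic groups and $IE_*(X)\cong E_*(Y)$ for every small resolution $Y\to X$.
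\end{corollary}

The problem in \cite{GMP} does not come with a list of axioms, so we stress that the corollary assumes no functoriality, exactness, or duality. If we work with pseudomanifolds and ask for naturality under open embeddings (Definition \ref{D: theory}), we can treat all ring spectra at once. Call a spectrum \emph{ordinary} if it is a product of suspensions of Eilenberg--MacLane spectra.

\begin{theorem}\label{T: classify}
A ring spectrum admits an intersection theory on oriented pseudomanifolds with strata of even codimension if and only if it is ordinary.
\end{theorem}

Rational spectra are ordinary, so this accounts for the rational hypothesis in \cite{Ba}. One might now give up small resolutions and ask only for duality. Morava $K$-theories are the most favorable case, as their coefficient rings are graded fields and there is no torsion of the Goresky--Siegel kind.

\begin{theorem}\label{T: duality}
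Let $E=K(n)$ at an odd prime, with $0<n<\infty$. There is a compact oriented stratified pseudomanifold $X$, whose singular strata have even codimension and whose links are products of three spheres, such that the constant sheaf $E$ on the regular stratum has no constructible extension to $X$ that is Verdier self-dual up to shift.
\end{theorem}

These links have torsion-free homology, so on $X$ all the middle perversity sheaves of \cite{Fr} coincide and are self-dual over $\Z$.

\paragraph{The main technical idea.}
A small resolution of the cone on a manifold $L^{2d-1}$ fills $L$ by a manifold having the homotopy type of a complex of dimension less than $d$. The ordinary homology classes of $L$ killed by the filling are those of degree at least $d$, so every homeomorphism of $L$ preserves them. But a map from high cells to low cells can be nonzero in $K$-theory, as the Adams map shows. We insert such a map into a diffeomorphism of a link bundle.

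The difficulty is to make the result of this twisting algebraic again. We extend the twist to a self-homeomorphism $h$ of a projective variety and show that $h$ relates two \emph{algebraic} vector bundles $V,V'$, exactly one of which becomes topologically trivial on the resolution. The projective bundles $\P(V)$ and $\P(V')$ are then homeomorphic. Their resolutions have the same $K$-groups, but a certain line bundle acts differently on these groups. Passing to hypersurfaces converts this multiplicative difference into an additive one, and surgery shows that the hypersurfaces are still homeomorphic. Our source of algebraic torsion is the Godeaux--Serre varieties, as in \cite{AH}. The use of the Lefschetz theorem as input for surgery follows the work of Kreck and Traving on complete intersections; see \cite{Kr}.

\paragraph{A question about higher heights.}
Remark \ref{R: Morava} gives an analogue of Theorem \ref{T: main} for all Morava $K$-theories on pseudomanifolds. We do not know whether projective examples exist for $K(n)$ with $n\geq2$.

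\paragraph{Outline of the paper.}
Section \ref{S: algebra} computes the mod $p$ $K$-theory of a hypersurface. Section \ref{S: twist} constructs $h$, $V$, and $V'$. Section \ref{S: main} proves Theorem \ref{T: main} and its corollary. Sections \ref{S: classify} and \ref{S: duality}, which can be read independently of these, prove Theorems \ref{T: classify} and \ref{T: duality}.

\paragraph{Prerequisites and assumptions.}
We use \cite{GM2,FrB} for pseudomanifolds and intersection homology. Varieties are over $\C$ and carry the classical topology, and $\P(V)$ is the bundle of lines in $V$. A map is $n$-connected if it is bijective on $\pi_i$ for $i<n$ and surjective on $\pi_n$. Through Section \ref{S: main}, $p$ is a fixed odd prime.

\section{Algebraic preliminaries}\label{S: algebra}

Let $R=ku/p$, so that $R_*=\F_p[v]$ with $|v|=2$. Here \emph{torsion} in an $R_*$-module means $v$-power torsion. The spectrum $R$ is homotopy commutative and has an $A_\infty$ structure \cite{An}. As $R_*$ is a graded PID, there are universal coefficient and K\"unneth short exact sequences \cite[IV.4]{EKMM}. Inverting $v$ gives mod $p$ $K$-theory, so $k_p(Y)$ is the rank of $R_*(Y)$.

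We use the complex orientation for which $v\,c_1(\lambda)$ maps to $\lambda-1$ in $K$-theory. Its formal group law is $x+y+vxy$, and hence
\begin{equation}\label{E: power}
c_1(\lambda^q)=v^{q-1}c_1(\lambda)^q\in R^2\qquad\text{if $q$ is a power of $p$.}
\end{equation}

\begin{lemma}\label{L: divisor}
Let $\mc Y$ be a smooth projective variety of dimension $n+1$. Let $Y$ be a smooth divisor whose inclusion $\iota$ is $n$-connected, and let $e=c_1(\mc O(Y))\in R^2(\mc Y)$. Then
\[k_p(Y)=\dim H_*(Y;\F_p)-4\beta-2\gamma(Y),\]
where $\beta$ depends only on $n$ and the graded module $R_*(\mc Y)$, and $\gamma(Y)$ is the dimension of the space of torsion elements of $R^{n+1}(Y)\oplus R^{n+2}(Y)$. Furthermore:
\begin{enumerate}
\item If $e=0$, then $\gamma(Y)=0$.
\item If $ez\neq0$ for a torsion class $z$ in $R^{n+1}(\mc Y)$ or $R^{n+2}(\mc Y)$, then $\gamma(Y)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
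Decompose $R_*(Y)$ into cyclic graded modules. To a summand $\F_p[v]/(v^a)$ generated in degree $i$, assign the interval $[i,j]$ with $j=i+2a+1$. This summand is nonzero in degrees $i,i+2,\dots,j-3$. The cofiber sequence $\Sigma^2R\to R\to H\F_p$ shows that $\dim H_*(Y;\F_p)$ is $k_p(Y)$ plus twice the number of intervals.

The number $\beta$ of intervals with $j\leq n$ is determined by the ranks of the powers of $v$ between degrees $\leq n-1$. In this range $R_*(Y)\cong R_*(\mc Y)$. By universal coefficients, an interval $[i,j]$ gives a cyclic summand of $R^*(Y)$ of the same length generated in degree $j$. So Poincar\'e duality $R^j(Y)\cong R_{2n-j}(Y)$ makes the collection of intervals symmetric under $[i,j]\mapsto[2n-j,2n-i]$, and there are also $\beta$ intervals with $i\geq n$.

The remaining intervals have $i<n<j$. These are precisely the torsion summands that are nonzero in degree $n-1$ or $n-2$, and each is nonzero in just one of these degrees. By duality their number is $\gamma(Y)$. This proves the formula.

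Now let $m\in\{n+1,n+2\}$. The Gysin map $\iota_!:R^m(Y)\to R^{m+2}(\mc Y)$ is dual to $\iota_*$ in degree $2n-m\leq n-1$, so it is injective. Also $\iota_!\iota^*z=ez$. Statement 2 follows, as $\iota^*z$ is a nonzero torsion class.

For statement 1, note that $H^i(\mc Y,Y;\F_p)=0$ for $i\leq n$, so $v$ is injective on $R^i(\mc Y,Y)$ for $i\leq n+3$. Thus a torsion class $y\in R^m(Y)$ has zero coboundary, and $y=\iota^*z$ for some $z$. Then $\iota_!y=ez=0$, so $y=0$.
\end{proof}

We will need the Godeaux--Serre varieties \cite[Proposition 6.6]{AH}: for each finite group $\Gamma$ and each $a\geq2$, there is a smooth projective variety of dimension $a$ with an $a$-connected map to $B\Gamma\times\C P^\infty$.

\begin{lemma}\label{L: long}
Let $A$ be a smooth projective variety, and suppose $e\in R^2(A)$ is not torsion. Then there is a smooth projective variety $T$ with finite fundamental group such that, for $n=\dim(A\times T)-1$, some torsion class $z\in R^*(A\times T)$ of degree $n+1$ or $n+2$ has $ez\neq0$.
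\end{lemma}

\begin{proof}
Projection to a suitable free summand gives a module map $\psi:R^*(A)\to\F_p[v]$ with $\psi(e)=v^s$. Let $q\geq s+2$ be a power of $p$. Let $T_0$ be a Godeaux--Serre variety for $\Z/q$ of dimension $2q+2$, let $\lambda$ be the line bundle of the standard character, and put $w=c_1(\lambda)^q$. By \eqref{E: power}, $v^{q-1}w=0$.

The lens space $S^{2q+1}/(\Z/q)$ maps to $T_0$ over $B\Z/q$. It is the circle bundle of $\mc O(q)$ over $\C P^q$, so by the Gysin sequence its $R$-cohomology contains $\F_p[v,y]/(y^{q+1},v^{q-1}y^q)$, with $y$ the pullback of $c_1(\lambda)$. Hence $v^{q-2}w\neq0$. It follows that $(\psi\otimes1)(e\otimes w)=v^sw\neq0$, so $e\times w\neq0$ by the K\"unneth sequence.

Take $T=T_0\times\P^m$ with $m>\dim A+\dim T_0$. There is an $i$ with $0\leq i\leq m$ and $2q+2i\in\{n+1,n+2\}$. The class $z=w\,c_1(\mc O_{\P^m}(1))^i$ has the required properties.
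\end{proof}

\section{Twisting a link by the Adams map}\label{S: twist}

In this section we construct a singular variety and a self-homeomorphism that moves an algebraic vector bundle to an essentially different one.

\textbf{Notation.} Fix $d\geq17$ with $d\equiv3\pmod{p-1}$, and put $r=d-7$ and $b=2d-5$. Let $G$ be a smooth projective surface with fundamental group $\Z/p$, let $\lambda$ be a line bundle of order $p$ on $G$, and put $t=\lambda-1\in\Ka_0(G)$. From $(1+t)^p=1$ and $t^3=0$ we get $pt=0$. The torsion subgroup of $H^2(G;\Z)$ is $\Z/p$, generated by the first Chern class of $\lambda$. Consequently $t$ generates the torsion subgroup of $K^0(G)$ and is not divisible by $p$ in $K^0(G)$.

\subsection{A variety with a small resolution}

Let $N_0$ be the blowup of $\P^3$ along a smooth plane cubic, let $Q$ be a smooth quadric fourfold, and let $N=N_0\times Q$. This is a simply connected $7$-fold with torsion-free cohomology.

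As $H_3(N_0)\cong\Z^2$ consists of spherical classes, we can choose $f_0:S^3\to N_0$ and $u\in K^{-1}(N_0)$ such that $f_0^*u$ is the generator represented by $S^3=SU(2)\subset U$. The real points of $Q$ form a sphere $S^4$ of self-intersection $\pm2$. Let $P=S^3\times S^1$, and define $f:P\to N$ by using $f_0\circ\mathrm{pr}$ in the first factor and a degree one map $P\to S^4\subset Q$ in the second.

Line bundles on $P$ are trivial, complex bundles on $S^3$ are trivial, and $TQ$ is stably a difference of sums of line bundles. So $f^*TN$ is stably trivial.

Embed $N$ in a projective space $\P(\C^a)$. On $\P(\mc O^2\oplus\mc O(-1)^r)\to N$ use fiber coordinates $[y_1:y_2:w_1:\dots:w_r]$, and let $Y_0$ be the hypersurface
\[y_1y_2=\sum_{i\leq j}q_{ij}w_iw_j,\]
where $q_{11}=0$ and the other $q_{ij}$ are general quadrics on $N$.

This hypersurface has dimension $d$ and is smooth. Indeed, it suffices to see that the right side defines a smooth divisor in $N\times\P^{r-1}$. Bertini's theorem applies away from $N\times[1:0:\dots:0]$. Along this locus the differential is $\sum_{j\geq2}q_{1j}\,dw_j$, which is nowhere zero because $r-1>7$.

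There are three disjoint sections $N_1,N_2,N_\infty$ of $Y_0\to N$, on which the only nonzero coordinate is $y_1,y_2,w_1$, respectively. Each dense open set $\{y_i\neq0\}$ is the total space of $\mc O(-1)^r$, with zero section $N_i$. In particular, $Y_0$ is simply connected.

The natural map $Y_0\to\P(\C^2\oplus(\C^a)^r)$ contracts $N_1$ and $N_2$ to two points and is an embedding elsewhere. For convenience we identify these two points of the image, which gives a projective variety $X_0$ \cite{Fe} with one singular point $x$. The map $\pi:Y_0\to X_0$ has exceptional fiber $F=N_1\sqcup N_2$, and it is small since $2\cdot7<d$.

Let $U$ be a small closed conical neighborhood of $x$, and let $M$ be the complement of its interior. Then $M$ is a simply connected manifold. Its boundary $L=L_1\sqcup L_2$ consists of two copies of the sphere bundle of $\mc O(-1)^r$. We will shrink $U$ when necessary. Data on $U$ will be called \emph{smooth} if on each of the two cones they extend smoothly to the ambient affine space. Let $j:N\to M$ be the section $N_\infty$.

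\begin{lemma}\label{L: tube}
There is an embedding $P\times D^b\times[0,1]\subset M$ that meets $\bd M$ exactly in its two ends, one in $L_1$ and one in $L_2$. Its core $P$ is homotopic in $M$ to $jf$, and $P\to L_1\to N$ is homotopic to $f$.
\end{lemma}

\begin{proof}
Since $q_{11}=0$, the locus on which all coordinates other than $y_i$ and $w_1$ vanish lies in $Y_0$. It is the bundle $\P(\mc O\oplus\mc O(-1))$ joining $N_i$ to $N_\infty$. A trivialization of $f^*\mc O(-1)$ therefore gives a homotopy from the copy of $f$ in $N_1$, through $jf$, to the copy in $N_2$, meeting $F$ only at its ends. Restrict this to $M$ and make it an embedding by general position. The normal bundle has rank $b>5$ and is stably trivial, as $TY_0|_{N_1}=TN\oplus\mc O(-1)^r$. Hence it is trivial.
\end{proof}

\subsection{The homeomorphism}

\begin{lemma}\label{L: Adams}
There is a smooth map $g:G\times D^b\to S^3=SU(2)$, equal to $1$ near $G\times\bd D^b$, whose class in $K^{-1}(G\times D^b,G\times\bd D^b)\cong K^0(G)$ is a nonzero multiple of $t$.
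\end{lemma}

\begin{proof}
Write $C^m=S^{m-1}\cup_pe^m$. The element $\alpha_1\in\pi_{2p}(S^3)$ has order $p$ and nonzero $e$-invariant. So it extends to a map $C^{2p+1}\to S^3$ inducing a surjection onto $\widetilde K^{-1}(C^{2p+1})=\Z/p$ \cite[Section 12]{Ad}. The Adams maps $C^{m+2p-2}\to C^m$ induce isomorphisms in $K$-theory \cite[Theorem 1.7]{Ad}. They exist as maps of spaces for $m\geq2p+1$ by the Freudenthal theorem; see also \cite{CN}. As $b+2\equiv3\pmod{2p-2}$, composing gives a map $C^{b+2}\to S^3$ that is surjective on $\widetilde K^{-1}$.

The map $C^{b+2}\to K(\Z/p,b+1)$ is $(b+2p-2)$-connected, and $\Sigma^bG_+$ has dimension $b+4$. So the suspension of a generator of $H^1(G;\Z/p)$ lifts to a map $\Sigma^bG_+\to C^{b+2}$. This map is nonzero on $H^{b+2}(-;\Z)$, since the generator has nonzero integral Bockstein. Thus the generator of $\widetilde K^{-1}(C^{b+2})$ pulls back to a torsion class of $K^0(G)$ with nonzero leading term in $H^2(G;\Z)$. Let $g$ be a smooth representative of the composite.
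\end{proof}

Take the tube of Lemma \ref{L: tube} to be radial near its ends, and prolong it along the rays of $U$ to a proper embedding of $S^3\times S^1\times D^b\times\R$ in $X_0-\{x\}$. Define $h:X_0\times G\to X_0\times G$ on the tube by
\[h(z,\theta,y,s;\sigma)=(g(\sigma,y)z,\theta,y,s;\sigma),\]
and let $h$ be the identity elsewhere. This is a diffeomorphism away from $x\times G$. Over $U$ it is the fiberwise cone on a diffeomorphism $\phi$ of $L\times G$, so it is a homeomorphism. It preserves orientation and commutes with projection to $G$.

Let $\bar u\in K^{-1}(L)$ be the pullback of $u$ on $L_1$ and zero on $L_2$. Write $\delta$ for the composite $K^{-1}(L)\to K^0(M,L)=K^0(X_0,U)\to K^0(X_0)$. Since $\bar u$ extends over $\pi^{-1}(U)$, we have $\pi^*\delta\bar u=0$. We call a class in $K^0$ of a variety \emph{algebraic} if it comes from the Grothendieck group $\Ka_0$ of vector bundles.

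\begin{lemma}\label{L: variation}\hfill
\begin{enumerate}
\item $h^*(\delta\bar u\times1)=\delta\bar u\times1+\kappa\times t$, where $\kappa\in K^0(X_0)$ is algebraic, restricts to zero at $x$, and has $\pi^*\kappa\notin pK^0(Y_0)$.
\item If $\mc N$ is a line bundle on $X_0$ trivialized over $U$, then on $X_0\times G$ there is a topological isomorphism $h^*\mc N\cong\mc N$ that is the identity over $U\times G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Represent $\bar u$ by a map from $L$ to the infinite unitary group that is constant on $L_2$ and is the projection to $SU(2)$ on $P\times D^b\subset L_1$. Then $(\bar u\circ\phi)\cdot\bar u^{-1}$ equals $g$ on $P\times D^b\times G$ and equals $1$ elsewhere. By Lemma \ref{L: Adams},
\[\phi^*(\bar u\times1)-\bar u\times1=c\,\mathrm{PD}_L[P]\times t,\]
where $c$ is an integer prime to $p$, $[P]$ is a $K$-homology fundamental class, and $\mathrm{PD}$ is Poincar\'e duality. Now $\delta\,\mathrm{PD}_L[P]=\pm\mathrm{PD}_M[P]$. By Lemma \ref{L: tube} this is $\pm j_!\eta$, where $\eta=\mathrm{PD}_Nf_*[P]$. So the formula holds with $\kappa=\pm c\,j_!\eta$.

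All of $K^0(N)=K^0(N_0)\otimes K^0(Q)$ is algebraic, by the blowup formula and the cell decomposition of $Q$. As $N_\infty$ lies in the smooth locus, pushforward along $j$ preserves perfect complexes and agrees with the topological Gysin map \cite{AH2}. Hence $\kappa$ is algebraic.

The pushforward of $\pi^*\kappa$ along $Y_0\to N$ is $\pm c\eta$. The top term of the Chern character of $f_*[P]$ is $\pm\mathrm{pt}\times[S^4]$, which is not divisible by $p$ because $[S^4]^2=\pm2$. On a complex with torsion-free homology, the top term of the Chern character of any $K$-homology class is integral. So $\eta$, and therefore $\pi^*\kappa$, is not divisible by $p$.

For statement 2, compare the relative Chern classes of $h^*\mc N$ and $\mc N$ in $H^2(M\times G,L\times G;\Z)$. They agree off the tube. So their difference comes from $H^2(P\times G\times(D^{b+1},\bd D^{b+1});\Z)$, which is zero.
\end{proof}

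\subsection{Algebraic vector bundles}

The class $\delta\bar u$ need not be algebraic, but we now show that its product with $t$ is. We use three facts about algebraic $K$-theory mod $p$.

First, there is a natural multiplicative map from algebraic to topological $K$-theory, defined on the level of spectra; see \cite{FW}. Second, for a smooth projective curve the map $\Ka_1(-;\Z/p)\to K^{-1}(-;\Z/p)$ is an isomorphism \cite{Su}. Third, $\Ka_*(-;\Z/p)$ has Mayer--Vietoris sequences for abstract blowup squares of complex varieties. This holds because it agrees with homotopy $K$-theory mod $p$ \cite{We}, which has such sequences \cite{Ha}.

\begin{lemma}\label{L: algebraic}
The class $\delta\bar u\times t\in K^0(X_0\times G)$ is algebraic.
\end{lemma}

\begin{proof}
By the blowup formula, $K^{-1}(N_0;\Z/p)$ comes from the plane cubic. So the reduction of $u$ lifts to some $\tilde u\in\Ka_1(N_0;\Z/p)$. As $pt=0$, there is a $\tau\in\Ka_1(G;\Z/p)$ with Bockstein $t$. Regard $\tilde u\times\tau$ as a class on $N_1\times G$, extended by zero on $N_2\times G$, and apply
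\[\Ka_2(F\times G;\Z/p)\to\Ka_1(X_0\times G;\Z/p)\to\Ka_0(X_0\times G).\]
The first map is the Mayer--Vietoris boundary for $\pi\times\mathrm{id}$, and the second is the Bockstein.

In topology these maps commute up to sign, and the first is pullback to $L\times G$ followed by $\pm\delta$. Since $u$ is an integral class, the Bockstein of $u\times\tau$ is $\pm u\times t$. So the algebraic class we have constructed maps to $\pm\delta\bar u\times t$.
\end{proof}

Put $B=X_0\times G\times G$ and $\tilde B=Y_0\times G\times G$. We continue to write $\pi:\tilde B\to B$, and we let $h$ act on $B$ using the last copy of $G$. Fix an ample line bundle $\mc O_B(1)$ that is an external product of bundles on the three factors. Lemma \ref{L: variation}(2) applies to it.

\begin{proposition}\label{P: bundles}
There are algebraic vector bundles $V,V'$ on $B$, of the same rank $k\geq33$, with $k$ a power of $p$, such that:
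\begin{enumerate}
\item In $K^0(\tilde B)$ we have $[\pi^*V]=k$ and $[\pi^*V']=k+\epsilon$, where $p\epsilon=0$ and $\epsilon\notin pK^0(\tilde B)$.
\item $V$ and $V'$ restrict to the same algebraic bundle $V_x$ on $x\times G\times G$.
\item Over $U\times G\times G$, both bundles can be smoothly identified with the pullback of $V_x$ so that the identity extends to a topological isomorphism $V'\cong h^*V$, smooth away from $x\times G\times G$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemmas \ref{L: variation} and \ref{L: algebraic}, the classes
\[\xi=\delta\bar u\times t\times1\qquad\text{and}\qquad\xi'=h^*\xi=\xi+\kappa\times t\times t\]
are both algebraic. They vanish on $x\times G\times G$. We have $\pi^*\xi=0$, while $\pi^*\xi'=\pi^*\kappa\times t\times t$ is killed by $p$. It is nonzero mod $p$ by the K\"unneth isomorphism for mod $p$ $K$-theory.

Every algebraic vector bundle on $B$ is a subbundle of a sum of copies of $\mc O_B(\ell)$ for $\ell\gg0$. So for large $\ell$ we can write
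\[\xi\cdot\mc O_B(-\ell)=[V]-k,\qquad\xi'\cdot\mc O_B(-\ell)=[V']-k\]
for algebraic bundles $V,V'$ of a common rank $k$. This gives statement 1 and $h^*[V]=[V']$.

Next add to $V$ the pullback of $V'|_{x\times G\times G}$, and add to $V'$ the pullback of the original $V|_{x\times G\times G}$. The new summands are topologically stably trivial, so the preceding properties persist, and now statement 2 holds.

The identity of $V_x$ extends to smooth identifications over $U\times G\times G$ once $U$ is small. These define a difference element of $V'$ and $h^*V$ in $K^0(B,U\times G\times G)$. This group injects into $K^0(B)$, because $B$ retracts to $x\times G\times G$. So the difference element is zero, and the identity extends over $B$ after adding trivial bundles. Add enough of them to make $k$ a power of $p$ that is at least $33$. Finally, smooth the extension outside a smaller cone.
\end{proof}

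\section{Homeomorphic varieties and their resolutions}\label{S: main}

In this section we prove Theorem \ref{T: main}. We define the varieties in Section \ref{S: construction}, show that they are homeomorphic in Section \ref{S: surgery}, and compare their resolutions in Section \ref{S: compare}.

\subsection{The construction}\label{S: construction}

\begin{lemma}\label{L: Euler}
The class $c_1(\mc O(k))\in R^2$ is zero on $\P(\pi^*V)$ and is not torsion on $\P(\pi^*V')$.
\end{lemma}

\begin{proof}
The Chern classes of $\pi^*V$ vanish, so $c_1(\mc O(1))^k=0$ on $\P(\pi^*V)$. Now use \eqref{E: power}.

On the other hand, $K^0(\P(\pi^*V'))$ is free over $K^0(\tilde B)$ on $1,\zeta,\dots,\zeta^{k-1}$, where $\zeta=\mc O(-1)$, and $\sum_i(-1)^i[\Lambda^i\pi^*V']\zeta^{k-i}=0$. So the coefficient of $\zeta^{k-1}$ in $\zeta^k-1$ is $k+\epsilon$, which is nonzero mod $p$. Hence $\mc O(k)-1$ is nonzero in mod $p$ $K$-theory.
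\end{proof}

Apply Lemma \ref{L: long} to this class on $A=\P(\pi^*V')$ to obtain $T$ and $n$. Put
\[\mc X=\P(V)\times T,\qquad\mc Y=\P(\pi^*V)\times T,\]
and define $\mc X',\mc Y'$ in the same way from $V'$. These varieties have dimension $n+1$. Both $\mc X$ and $\mc X'$ have singular locus $Z=\P(V_x)\times T$.

Let $\mc N$ be the external product of $\mc O_B(1)$ with an ample bundle on $T$. For $q$ a power of $p$, let $\mc L$ and $\mc L'$ be the bundles $(\mc O(1)\otimes\mc N^q)^k$ on $\mc X$ and $\mc X'$. We choose $q$ so large that:
\begin{enumerate}
\item[(a)] $\mc O(1)\otimes\mc N^q$ is very ample on both varieties;
\item[(b)] every section of $\mc L|_Z=\mc L'|_Z$ extends to $\mc X$ and to $\mc X'$;
\item[(c)] $q>\dim(\tilde B\times T)$.
\end{enumerate}
Condition (b) is arranged by Serre vanishing on $B\times T$, applied to the $k$th symmetric powers of the duals of $V$ and $V'$. By (c) and \eqref{E: power}, $c_1(\mc N^q)=0$ in $R^2(\tilde B\times T)$. So on $\mc Y$ and $\mc Y'$ the classes $c_1(\mc L)$ and $c_1(\mc L')$ are the pullbacks of the classes in Lemma \ref{L: Euler}.

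Let $s$ be a general section of $\mc L$, with zero set $X$, and let $Y\subset\mc Y$ be the preimage of $X$. By Bertini's theorem, $s$ is transverse to zero on $Z$, on $\mc X-Z$, and on $\mc Y$. Put $D=X\cap Z$. It has codimension $d$ in $X$, so $Y\to X$ is a small resolution. Moreover,
\begin{equation}\label{E: Lefschetz}
Y\to\mc Y\quad\text{and}\quad X-D\to\mc X-Z\quad\text{are $n$-connected.}
\end{equation}
This is the Lefschetz theorem of \cite[Part II, Section 1.1]{SMT}, which applies to the preimage of a general hyperplane under any map from a smooth variety to projective space that is small onto its image. The same statements hold for a general section $s'$ of $\mc L'$, giving $X'$ and $Y'$.

\begin{lemma}\label{L: sections}
We can choose $s,s'$ as above so that $s|_Z=s'|_Z$ and so that $X-D$ has two copies of $S^n\times S^n$ as connected summands.
\end{lemma}

\begin{proof}
The singularity $z_1^3+z_2^{17}+z_3^2+\dots+z_{n+1}^2$ has Milnor number $32$, so it is determined by its $33$-jet. Its Milnor fiber is parallelizable and $(n-1)$-connected, with unimodular intersection form of rank $32$, and with signature $\pm24$ when $n$ is even \cite{Br}. In either parity, its quadratic form therefore contains two hyperbolic planes. By the Whitney trick these are represented by two connected summands $S^n\times S^n$.

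As $\mc L$ is the $k$th power of a very ample bundle and $k\geq33$, some section has this singularity at a point of $\mc X-Z$. The zero sets of all nearby general sections contain the Milnor fiber. So the acceptable sections $s$ contain a nonempty classical open set. By (b), their restrictions to $Z$ contain a nonempty open set, while the restrictions of the general sections $s'$ are dense. These two sets must meet.
\end{proof}

We fix such $s$ and $s'$. In particular, $X'\cap Z=D$.

\subsection{The homeomorphism type}\label{S: surgery}

We use the following cancellation theorem of Kreck \cite[Theorem 4 and Section 7]{Kr}; see \cite[Section 2.1]{CS} for the formulation with boundary.

\begin{theorem}[Kreck]\label{T: Kreck}
Let $W,W'$ be compact connected smooth $2n$-manifolds, $n>7$, with the same boundary and the same Euler characteristic. Suppose their stable normal bundles have $n$-connected lifts to a fibration $\mc B\to BO$ that agree on the boundary and are bordant over $\mc B$ relative to the boundary. If $\pi_1(W)$ is finite and $W$ has two connected summands $S^n\times S^n$, then the identity of the boundary extends to a diffeomorphism $W\cong W'$.
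\end{theorem}

In the references $\mc B$ may be required to be the normal $(n-1)$-type. One reduces to that case by a Moore--Postnikov factorization of $\mc B\to BO$.

\begin{proposition}\label{P: homeo}
There is an orientation-preserving homeomorphism $X\cong X'$.
\end{proposition}

\begin{proof}
\emph{Straightening near $Z$.} By Proposition \ref{P: bundles}, the parts of $\mc X$ and $\mc X'$ over $U$ are smoothly identified with $U\times Z$. After trivializing the ample bundle of $X_0$ over $U$, the bundles $\mc L$ and $\mc L'$ there become the pullback of $\mc L|_Z$. Take $U$ so small that each $s(a,-)$, for $a\in U$, is $C^1$-close to $s|_Z$. Let $\chi$ be a radial cutoff function, supported in the interior of $U$ and equal to $1$ near $x$, and set
\[\hat s(a,z)=(1-\chi(a))s(a,z)+\chi(a)s(x,z).\]

For each $a$, the zero sets of $s(a,-)$ and $\hat s(a,-)$ are transversely cut out graphs over $D$ in a tubular neighborhood of $D\subset Z$. Sliding along the fibers of that neighborhood gives a homeomorphism from $X$ to $\hat X=\hat s^{-1}(0)$. It is a diffeomorphism off $D$, and there it is homotopic to the inclusion into $\mc X-Z$. Define $\hat s'$ and $\hat X'$ similarly. Now shrink $U$ so that both sections are pulled back from $Z$ on a neighborhood of $U\times Z$.

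\emph{Comparison inside one space.} The isomorphism $V'\cong h^*V$ gives a homeomorphism $H:\mc X'\to\mc X$ that is a diffeomorphism off $Z$. It preserves $U\times Z$ and commutes there with projection to $Z$. By Lemma \ref{L: variation}(2), $H$ is covered by an isomorphism $\mc L'\to\mc L$ that is the identity of $\mc L|_Z$ over $U\times Z$. We may take this isomorphism to be smooth off $Z$. Thus $\hat X$ and $H(\hat X')$ are zero sets of two sections of $\mc L$ that coincide on $U\times Z$, and, after shrinking $U$ once more, on a neighborhood of it.

Let $\mc M\subset\mc X$ be the part over $M$, and put $W=\hat X\cap\mc M$ and $W'=H(\hat X')\cap\mc M$. These manifolds have the common boundary $L\times D$. A transverse homotopy of sections, constant near $\bd\mc M$, gives a bordism from $W$ to $W'$ relative to the boundary. It lies in $\mc M\times[0,1]$ and has normal bundle $\mc L$. So $W$ and $W'$ are bordant over the map $\mc M\to BO$ classifying $\nu_{\mc M}\oplus\mc L$. Both inclusions into $\mc M$ are $n$-connected by \eqref{E: Lefschetz}.

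\emph{Cancellation.} The group $\pi_1(W)\cong\pi_1(G\times G\times T)$ is finite, and $W$ has the required summands by Lemma \ref{L: sections}. The bundles $\pi^*V$ and $\pi^*V'$ both have trivial rational Chern classes, so the adjunction formula gives the same Euler characteristic for $Y$ and $Y'$. The manifolds $W$ and $W'$ are obtained from these by removing a tubular neighborhood of $F\times D$, so they also have the same Euler characteristic.

Theorem \ref{T: Kreck} now gives a diffeomorphism $W\cong W'$ fixing the boundary. Extending it by the identity of $U\times D$, we obtain
\[X\cong\hat X\cong H(\hat X')\cong\hat X'\cong X'.\]
Each of these maps preserves orientation.
\end{proof}

\subsection{The resolutions}\label{S: compare}

\begin{proof}[Proof of Theorem \ref{T: main}]
By Proposition \ref{P: homeo} and the topological invariance of intersection homology, $H_*(Y;\F_p)\cong H_*(Y';\F_p)$. By the projective bundle theorem, $R_*(\mc Y)\cong R_*(\mc Y')$. So Lemma \ref{L: divisor}, which applies by \eqref{E: Lefschetz}, gives
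\[k_p(Y)-k_p(Y')=2\gamma(Y')-2\gamma(Y).\]
As $c_1(\mc L)=0$ on $\mc Y$, we have $\gamma(Y)=0$. By the choice of $T$, we have $\gamma(Y')>0$. Hence $k_p(Y)>k_p(Y')$.

Finally, replace $X$ and $X'$ by their normalizations. Topologically this separates the two branches of $U\times D$, so the homeomorphism lifts. The varieties $Y$ and $Y'$ remain small resolutions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C: main}]
It suffices to show that the graded abelian group $E_*(Y)$ determines $k_p(Y)$. By the Bockstein sequence, it determines the dimensions of the groups $E_i(Y;\Z/p)$. For $KU$ and $ku$, the sum of two consecutive dimensions in large degree is $k_p(Y)$. For $KO$ and $ko$ the same holds with four consecutive dimensions, as $p$ is odd.

For the three bordism theories, $E/p$ is a wedge of suspensions of $P(1)=BP/p$, so we know the Poincar\'e series of $P(1)_*(Y)$. This is a finitely presented module over $P(1)_*=\F_p[v_1,v_2,\dots]$, so it has a finite graded free resolution. The ratio of its Poincar\'e series to that of $P(1)_*$ is therefore a polynomial whose value at $1$ is the rank of the module. By \cite[Theorem 3.1]{JW}, $v_1^{-1}P(1)_*(Y)$ is free of the same rank as $K(1)_*(Y)$, and this rank is $k_p(Y)$.
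\end{proof}

\section{Intersection theories on pseudomanifolds}\label{S: classify}

In this section we prove Theorem \ref{T: classify}. Let $\mathscr P$ be the category of oriented topological pseudomanifolds that admit a stratification with strata of even codimension. Its morphisms are the orientation-preserving open embeddings, which need not respect any stratification.

A \emph{small resolution} of $X\in\mathscr P$ is a proper surjection $Y\to X$ from an oriented manifold with the following properties for some such stratification. It is an orientation-preserving homeomorphism over the union $X^\circ$ of the regular strata. Over each singular stratum $Z$ it is a bundle whose fiber is a compact polyhedron of dimension less than $\frac12\operatorname{codim}Z$.

\begin{definition}\label{D: theory}
An \emph{intersection theory} for a spectrum $E$ is a functor $IE_*$ from $\mathscr P$ to graded abelian groups, naturally identified with $E_*$ on manifolds, such that for each small resolution $Y\to X$ there is an isomorphism $IE_*(X)\cong E_*(Y)$ commuting with the maps from $E_*(X^\circ)$.
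\end{definition}

\begin{lemma}\label{L: slide}
Suppose the ring spectrum $E$ has an intersection theory. Let $A$ be a simply connected finite complex of dimension less than $d$, with $d\geq4$. Then every $\alpha\in\pi_d(A)$ has zero Hurewicz image in $\widetilde E_d(A)$.
\end{lemma}

\begin{proof}
We may take $A$ to be a polyhedron in $\R^{2d}$, with smooth regular neighborhood $O$. The boundary connected sums
\[W=O\,\natural\,(S^d\times D^d)\subset\R^{2d},\qquad W_0=O\,\natural\,(D^{d+1}\times S^{d-1})\]
have the same boundary $L=\bd O\,\#\,(S^d\times S^{d-1})$. Collapsing the second summands gives maps $\rho:W\to A$ and $\rho_0:W_0\to A$ that agree on $L$. Let $\iota\in\pi_d(L)$ be the class of $S^d\times\mathrm{pt}$.

By the Whitney trick and general position, $\iota+\alpha\in\pi_d(W)$ is represented by an embedded sphere disjoint from $A$. Its normal bundle is trivial, since an embedded $d$-sphere in $\R^{2d}$ is unknotted \cite{Hae}. Join a tubular neighborhood of this sphere to a smaller copy of $O$ by a $1$-handle. The result is a copy of $W$ in the interior of $W$.

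The inclusion of this copy is the homotopy equivalence of $A\vee S^d$ that fixes $A$ and sends $\iota$ to $\iota+\alpha$. The spines have codimension at least three, so the region between the two copies is a simply connected $h$-cobordism. Hence this homotopy equivalence is realized by an orientation-preserving diffeomorphism of $W$. Let $\phi$ be its restriction to $L$. Then
\[\rho_{0*}\phi_*\iota=\rho_*\phi_*\iota=\alpha.\]

Collapsing the spine $A\vee S^{d-1}$ makes the interior of $W_0$ a small resolution of the open cone $cL$. So $E_*(L)\to E_*(W_0)$ has the same kernel as $E_*(L)\to IE_*(cL)$. This kernel is preserved by $\phi$, because the cone on $\phi$ is a homeomorphism. It contains the Hurewicz image of $\iota$, and hence that of $\phi_*\iota$. Applying $\rho_{0*}$ proves the lemma.
\end{proof}

\begin{lemma}\label{L: ordinary}
Let $E$ be a ring spectrum. Suppose that for every finite spectrum $C$ with cells in positive dimensions, every map $C\to\Sp$ becomes null when composed with the unit $\Sp\to E$. Then $E$ is ordinary.
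\end{lemma}

\begin{proof}
Give $H\Z$ a cell structure with finite skeleta $H^{(m)}$, one $0$-cell, and no $1$-cells. The fiber of $\Sp\to H^{(m)}$ has cells in positive dimensions, so the unit extends over $H^{(m)}$. Using the multiplication of $E$, we see that $E\to H^{(m)}\wedge E$ is split injective. Thus $\pi_*E\to\pi_*(H\Z\wedge E)$ is a direct limit of split injections.

For a finite spectrum $C$, the map of Atiyah--Hirzebruch spectral sequences for $E^*(C)\to(H\Z\wedge E)^*(C)$ is therefore injective at $E_2$. The second sequence collapses, as $H\Z\wedge E$ is ordinary. So the first collapses as well.

Take $C=H^{(m+2)}$. The obstruction to extending a class in $E^0(H^{(m+1)})$ over $C$ is a cellular cochain that is eventually a boundary in this spectral sequence, so it is a cellular coboundary. Hence the class extends after a change that does not affect its restriction to $H^{(m)}$. By induction and the Milnor sequence, the unit extends over $H\Z$.

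Now $E\to H\Z\wedge E$ splits, so the Hurewicz map of $E$ is split injective. A splitting gives a map $E\to H\Z\wedge E\to\prod_i\Sigma^iH(\pi_iE)$ that is an isomorphism on homotopy groups.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T: classify}]
Suppose $E$ has an intersection theory. A map $C\to\Sp$ as in Lemma \ref{L: ordinary} is Spanier--Whitehead dual to a map from $\Sp$ to a finite spectrum with cells in negative dimensions. After enough suspensions this is a map $S^d\to A$ as in Lemma \ref{L: slide}. Its Hurewicz image is zero, which says that $C\to\Sp\to E$ is null. So $E$ is ordinary.

Conversely, if $E$ is ordinary, put $IE_m(X)=\bigoplus_iI^{\bar m}H_{m-i}(X;\pi_iE)$. Topological invariance \cite{Ki}, \cite[Section 5.5]{FrB} makes this a functor on $\mathscr P$. The small resolution property is that of \cite[Section 6.2]{GM2}, whose proof applies to any coefficient group $\Gamma$.

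Explicitly, let $f:Y\to X$ be small and let $Z$ be a stratum of codimension $2c$. The stalks of $Rf_*\Gamma$ on $Z$ vanish in degrees $\geq c$, by the dimension of the fibers. The attaching map is an isomorphism in degrees $\leq c-1$, since $f^{-1}(Z)$ has codimension at least $c+1$ in the manifold $Y$. So $Rf_*\Gamma$ is the Deligne sheaf, by an isomorphism extending the identity on $X^\circ$. Now take hypercohomology with compact supports.
\end{proof}

\begin{remark}\label{R: Morava}
Let $E=K(n)$ at any prime, with $0<n<\infty$. As $E$ is not ordinary, some $\alpha$ as in Lemma \ref{L: slide} has nonzero Hurewicz image. The corresponding $\phi$ does not preserve the kernel of $E_*(L)\to E_*(W_0)$. By the Mayer--Vietoris sequence, $W_0\cup_{\mathrm{id}}W_0$ and $W_0\cup_\phi W_0$ then have $E$-homology of different ranks. Both are small resolutions of the suspension of $L$. So for these theories the naturality in Definition \ref{D: theory} can be dispensed with.
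\end{remark}

\section{Self-duality}\label{S: duality}

In this section $E=K(n)$ at an odd prime, with $0<n<\infty$. A sheaf of $E$-module spectra is \emph{constructible} if it is locally constant on strata and its stalks have finite rank over the graded field $E^*$. Verdier duality exchanges stalks and costalks, so those of a self-dual sheaf have equal ranks at each point. This is the only consequence of self-duality that we use. Our obstruction comes from the monodromy of a link bundle, as do the obstructions to intersection spaces in \cite{AB}.

\paragraph{The link bundle.}
By the periodicity theorem \cite{HS}, there is a generalized Moore complex $C$ of type $n$ with a self map $\Sigma^eC\to C$, $e>0$, that is an $E$-equivalence. It has $2^n$ cells and its $E$-cohomology has rank $2^n$, so the collapse $C\to S^a$ to the top cell is nonzero in reduced $E$-cohomology. After suspending, these are maps of spaces and $a$ is odd.

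Iterating the self map gives a finite complex $T_1$, a suspension of $C$, and a map $T_1\wedge S^a\wedge S^a\to S^a$ that is nonzero in reduced $E$-cohomology. Let $g_1:T_1\times S^a\times S^a\to S^a$ be the induced map. Also let $T_0=S^a$, and let $g_0:T_0\times S^a\times S^a\to S^a$ be the first projection.

Let $L=S^a\times S^a\times S^a$. Then $E^*(L)$ is the exterior algebra on the pullbacks $u_1,u_2,u_3$ of the generator $u\in\widetilde E^a(S^a)$. Write $\bd_i=\bd/\bd u_i$.

For $y\in S^a$, let $\rho(y)\in SO(a+1)$ be the product of the reflection in $y^\perp$ with a fixed reflection. As $a$ is odd, $y\mapsto\rho(y)z$ has degree $\pm2$ for fixed $z$. The action map $(y,z)\mapsto\rho(y)z$ therefore pulls $u$ back to $\pm2u\times1+1\times u$. There is no term $u\times u$, since $E^{-a}=0$.

For $i=0,1$, define a family of homeomorphisms $\phi_i:T_i\times L\to L$ by
\[\phi_i(\sigma,z_1,z_2,z_3)=(\rho(g_i(\sigma,z_2,z_3))z_1,\,z_2,\,z_3).\]
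Then $\phi_i^*\omega=\omega\pm2\,g_i^*u\cdot\bd_1\omega$ for $\omega\in E^*(L)$. Explicitly,
\begin{equation}\label{E: monodromy}
\phi_0^*\omega=1\otimes\omega+c_0\otimes\bd_1\omega,\qquad
\phi_1^*\omega=1\otimes\omega+c_1\otimes u_2u_3\bd_1\omega,
\end{equation}
with $0\neq c_i\in E^*(T_i)$.

Permuting the factors of $L$ cyclically gives six families. Use them as clutching functions for an oriented $L$-bundle over the wedge $J$ of the six corresponding suspensions $\Sigma T_i$. Let $Z$ be the boundary of a regular neighborhood of $J$ in a Euclidean space of large dimension, so that $Z\to J$ has a homotopy section. Pull the bundle back to $Z$, and let $X$ be its fiberwise suspension. This is a compact oriented pseudomanifold. Its two singular strata are copies of $Z$, with link $L$ and even codimension $3a+1$.

\begin{proof}[Proof of Theorem \ref{T: duality}]
Let $\mc S$ be a constructible extension of $E$. Let $i$ be the inclusion of one singular stratum $Z$, and let $j$ be that of the regular stratum. There is a fiber sequence of locally constant sheaves on $Z$,
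\[i^!\mc S\to i^*\mc S\to i^*j_*E,\]
whose last term is the fiberwise $E$-cochains of the link bundle. At a point $z\in Z$, let $\Lambda\subset E^*(L)$ be the image of $\pi_*\mc S_z$. The costalk at $z$ is a shift of $(i^!\mc S)_z$. So the long exact sequence gives
\[\operatorname{rank}(\text{stalk})-\operatorname{rank}(\text{costalk})=2\operatorname{rank}\Lambda-8.\]
It suffices to show that $\Lambda$ does not have rank $4$.

Pull back to one of the suspensions $\Sigma T_i$. A map of locally constant sheaves intertwines their clutching maps. By the K\"unneth isomorphism, it follows that $\phi_i^*\Lambda\subset E^*(T_i)\otimes\Lambda$. So by \eqref{E: monodromy}, $\Lambda$ is preserved by the six operators
\[\bd_1,\quad\bd_2,\quad\bd_3,\quad u_2u_3\bd_1,\quad u_3u_1\bd_2,\quad u_1u_2\bd_3.\]

If $\Lambda\subset E^*\cdot1$, its rank is at most $1$. Otherwise, applying the $\bd_i$ produces an element of $\Lambda$ of polynomial degree exactly one. Say its coefficient of $u_1$ is nonzero. Applying $u_2u_3\bd_1$ shows that $u_2u_3\in\Lambda$. Then $u_2,u_3,1\in\Lambda$, then $u_3u_1,u_1u_2\in\Lambda$, and finally $u_1\in\Lambda$. So $\Lambda$ has rank at least $7$.
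\end{proof}

\begin{remark}
With ordinary coefficients the span of $1,u_1,u_2,u_3$ is invariant, and it is the stalk of the Deligne sheaf. The operators $u_2u_3\bd_1$, $u_3u_1\bd_2$, and $u_1u_2\bd_3$ raise the degree in the link, which monodromy in ordinary cohomology never does.
\end{remark}

\end{document}
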